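\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Wh}{\mathrm{Wh}}

\title{Property 2R holds for Whitehead doubles and infinitely many pretzel knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the generalized Property R conjecture for every two-component link that contains either an untwisted Whitehead double or a pretzel knot $P(-3,3,n)$ with $n\neq0$. In other words, these knots have Property 2R. To our knowledge, the unknot was previously the only knot known to have this property non-vacuously. The excluded knot $P(-3,3,0)$ is the square knot, for which Gompf, Scharlemann, and Thompson conjectured that it fails.
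\end{abstract}

\maketitle

\section{Introduction}

An $m$-component link in $S^3$ is called an \emph{R-link} if some integral surgery on it produces $\#^m(S^1\times S^2)$; all of the framings and linking numbers are then zero. Gabai's Property R theorem \cite{gabai3} says that the unknot is the only R-link with one component, and the generalized Property R conjecture \cite[Problem~1.82]{kirby} predicts that every R-link can be turned into an unlink by handleslides. Gompf, Scharlemann, and Thompson \cite{gst} proposed studying the case $m=2$ one knot at a time. They say that $K$ has \emph{Property 2R} if
\[ K\cup J \text{ is an R-link}\quad\Longrightarrow\quad K\cup J \text{ is handleslide equivalent to the unlink}. \]
We call such a knot $J$ a \emph{partner} of $K$.

Many knots have Property 2R because they have no partners at all, for example those which are not slice in any homotopy $4$-ball. But every ribbon knot of fusion number one, meaning every band sum of a two-component unlink, does have a partner, and then one must control all of the others. This was done for the unknot in \cite[Proposition~3.2]{gst}. We are not aware of any other knot which has a partner and was known to have Property 2R. Our main result provides infinitely many:

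\begin{theorem}\label{thm:main}
Let $K$ be either a pretzel knot $P(-3,3,n)$ with $n\neq0$, or the untwisted Whitehead double $\Wh(C)$, with either clasp, of a nontrivial knot $C$. Then every partner of $K$ can be unknotted by sliding it over $K$. In particular, $K$ has Property 2R.
\end{theorem}

The last assertion follows from the one before it, since the unknot has Property 2R. The pretzel knots all have fusion number one, and up to mirroring they begin with $6_1$, $8_{20}$, $9_{46}$, and $10_{140}$. The knot $\Wh(C)$ has a partner whenever $C$ has fusion number one; see Remark~\ref{rem:wh}.

The hypothesis $n\neq0$ is probably necessary. The knot $P(-3,3,0)$ is the square knot, and it has infinitely many partners which are proposed in \cite{gst} as counterexamples to the conjecture. Meier and Zupan \cite{mz} proved that the knots $T_{p,q}\#T_{-p,q}$ satisfy a weak form of Property 2R, in which one may add split unknots and canceling Hopf pairs. No such stabilization is needed in Theorem~\ref{thm:main}.

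Together with \cite{lp}, Theorem~\ref{thm:main} implies that a homotopy $4$-sphere is standard if it has a handle decomposition with no $1$-handles and two $2$-handles, one of which is attached along $K$. Our proof also gives a special case of the conjecture that $\Wh(C)$ is slice only if $C$ is slice (see \cite[Conjecture~1]{ms}):

\begin{corollary}\label{cor:slice}
If $\Wh(C)$ belongs to a two-component R-link, for instance if it has fusion number one, then $C$ is smoothly slice.
\end{corollary}

Our starting point is the work of Baldwin and Sivek \cite{bs}, who proved that $0$ is a characterizing slope for the knots $P(-3,3,2k+1)$ and for certain twisted doubles of trefoils. One of their key observations is that the $0$-surgeries on these knots are very rigid: a genus-one Seifert surface caps off to a canonical torus, whose complement is a simple graph manifold. Merz and Santoro \cite{ms} recently used the same structure to treat untwisted doubles. Those papers use the torus to compare two knots with the same $0$-surgery. We use it instead to locate a second knot \emph{inside} the $0$-surgery. We move the partner off the torus, and then fill the resulting boundary components so that known theorems about reducible surgeries apply.

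One should not expect this to work for all knots of genus one. The proof of \cite[Theorem~3.3]{gst} shows that if the square knot does not have Property 2R, then some knot of genus one does not have it either.

\subsection*{Organization}
In Section~\ref{sec:general} we prove some general facts about partners of genus-one knots. We apply them to $P(-3,3,n)$ with $n$ odd in Section~\ref{sec:odd}, and to Whitehead doubles in Section~\ref{sec:wh}. For even $n$ the pretzel knots are fibered of genus two, and we handle them in Section~\ref{sec:even}. Theorem~\ref{thm:main} is the combination of Theorems~\ref{thm:odd}, \ref{thm:wh}, and \ref{thm:even}.

\section{Partners of genus-one knots}\label{sec:general}

Throughout, $K$ is a nontrivial knot with partner $J$, and we write
\[ Y=S^3_0(K),\qquad W=\#^2(S^1\times S^2). \]
We view $J$ as a framed, nullhomologous knot in $Y$. If a manifold $Z$ contains $J$, then $Z^\circ$ denotes the exterior of $J$ in $Z$, and $Z_J$ the result of surgery on $J$; thus $Y_J\cong W$. We write $Z(s)$ for the Dehn filling of $Z$ along a slope $s$. Gabai proved that $Y$ is irreducible \cite[Corollary~8.3]{gabai3}. It is therefore not a summand of $W$, so $J$ does not lie in a ball in $Y$.

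We begin with some standard observations.

\begin{lemma}\label{lem:basic}\leavevmode
\begin{enumerate}
\item If $J$ is isotopic in $Y$ to a knot $J'$ in the exterior of $K$, then $K\cup J'$ is obtained from $K\cup J$ by sliding $J$ over $K$. In particular, $J'$ is a partner of $K$.
\item If $K$ bounds a disk in $S^3_0(J)$, then $J$ is unknotted.
\item Every knot $K$ of fusion number one has an unknotted partner $U$, and bounds a disk in $S^3_0(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A generic isotopy in $Y$ crosses the core of the surgery solid torus finitely many times, and each crossing is a handleslide. This proves (1). In (2) we have $W\cong S^3_0(J)\#(S^1\times S^2)$, so $S^3_0(J)\cong S^1\times S^2$ and Property R applies.

For (3), write $K$ as a band sum of an unlink $U_1\cup U_2$. Let $U$ be a $0$-framed pushoff of $U_1$ along a thin annulus which avoids the band. In $S^3_0(U)$ the knot $U_1$ bounds a disk that misses $U_2$ and the interior of the band, so $K$ is isotopic there to the unknot $U_2$. Since $K$ and $U$ have linking number zero, the $0$-surgery on $K\cup U$ is $W$.
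\end{proof}

We will use each of the following theorems twice.

\begin{theorem}[{\cite[Corollary~2.4]{gabai2}}]\label{thm:gabai}
Let $E$ be a compact, oriented, irreducible $3$-manifold whose boundary is a union of tori, and let $S$ be a Thurston norm-minimizing surface which is disjoint from a component $P$ of $\partial E$. Then $S$ remains norm-minimizing in all but at most one Dehn filling of $P$.
\end{theorem}

\begin{theorem}[{\cite[Theorem~6.1]{scharlemann}}]\label{thm:sch}
Let $M$ be a compact, oriented $3$-manifold with compressible boundary, and let $J\subset M$ be a knot whose exterior is irreducible and has incompressible boundary. If a nontrivial surgery on $J$ is reducible, then $J$ is a cable knot and the surgery slope is that of the cabling annulus.
\end{theorem}

In that case, if $J$ is the $(p,q)$-cable of $J_1$ with $p\geq2$, then the surgery is the connected sum of a lens space of order $p$ and the $\frac qp$-surgery on $J_1$ \cite[\S7]{gordon}.

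Now suppose that $K$ has a Seifert surface $F$ of genus one. We cap it off to get a torus $T\subset Y$, and cut $Y$ along $T$ to get a manifold $N$ with boundary $T_+\sqcup T_-$. A slope or homology class $x$ on $T$ has copies $x_\pm$ on $T_\pm$. We have $H_1(N)\cong H_1(S^3\setminus F)\cong\Z^2$, and the maps $x\mapsto x_\pm$ are given by a Seifert matrix and its transpose. The sum and difference of these matrices have odd determinant, so
\begin{equation}\label{eq:match}
x_+\neq\pm x_- \text{ in } H_1(N;\Q)\quad\text{for all nonzero } x\in H_1(T;\Q).
\end{equation}

The first step of the next proof follows that of \cite[Theorem~3.3]{gst}.

\begin{proposition}\label{prop:general}
Suppose that every non-separating torus in $Y$ is isotopic to $T$. Then $J$ can be isotoped into $N$, and after possibly exchanging $T_+$ and $T_-$ we have
\[ N_J\cong V\#X, \]
where $V$ is a solid torus with boundary $T_+$, and $\partial X=T_-$. If $c$ is the slope on $T$ for which $c_+$ is the meridian of $V$, then $X(c_-)\cong S^1\times S^2$.

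Moreover, let $\ell\subset H_1(N;\Q)$ be the span of $[J]$. Then $[c_+]\in\ell$, and one of the following holds:
\begin{enumerate}
\item[(a)] $b_1(X)=1$, the manifold $X$ is irreducible, and $[c_-]\in\ell$;
\item[(b)] $b_1(X)=2$ and $\ell=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The manifold $Y^\circ$ is irreducible, since $J$ does not lie in a ball. Because $J$ is nullhomologous, the class $[T]$ is represented by a closed surface in $Y^\circ$, and we let $S$ be a norm-minimizing one. If $S$ had positive norm, then it would fail to be norm-minimizing both in $Y$, which contains $T$, and in $W$, whose Thurston norm vanishes. This contradicts Theorem~\ref{thm:gabai}. So some component of $S$ is a torus which does not separate $Y$. By hypothesis it is isotopic to $T$, and thus we can isotope $J$ into $N$.

The group $\pi_1(W)$ is free, so $T$ compresses in $W$. We label the boundary of $N$ so that $T_+$ compresses in $N_J$, and this gives the splitting $N_J\cong V\#X$. Regluing $T_+$ to $T_-$ yields
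\[ W\cong X(c_-)\#(S^1\times S^2), \]
so $X(c_-)\cong S^1\times S^2$. That is, $X$ is the exterior of a knot $\kappa\subset S^1\times S^2$ with meridian $c_-$.

The kernel of $H_1(N^\circ;\Q)\to H_1(N_J;\Q)$ is spanned by the framing curve of $J$. Hence any class in $H_1(\partial N;\Q)$ that dies in $N_J$ is sent into $\ell$, and in particular $[c_+]\in\ell$. If $\kappa$ is homologically nontrivial, then $X$ is irreducible, $b_1(X)=1$, and $c_-$ is rationally nullhomologous in $X$. This is case (a).

Otherwise $b_1(X)=2$, and so $b_1(N_J)=3$. Since $b_1(N^\circ)\leq b_1(N)+1=3$, the framing curve must be zero in $H_1(N^\circ;\Q)$. Then $\ell=0$, which is case (b).
\end{proof}

\section{The odd pretzel case}\label{sec:odd}

By a \emph{cable space} we mean a manifold which is Seifert fibered over the annulus with exactly one singular fiber. We will rely on the following description of $N$, which Baldwin and Sivek deduced from \cite{cc} and \cite{ij}.

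\begin{lemma}[{\cite[Lemma~4.1]{bs}}]\label{lem:bs}
If $K=P(-3,3,n)$ with $n$ odd, then $K$ has genus one, $T$ is the only JSJ torus of $Y$, and $N$ is the exterior of the torus link $T_{2,4}$. In particular, $N$ is a cable space.
\end{lemma}

In a cable space, every incompressible torus is boundary-parallel, and every essential annulus is isotopic to a vertical one. The inclusion of either boundary torus is an isomorphism on $H_1(-;\Q)$, and filling either one along a slope at distance one from the fiber gives a solid torus. The last fact lets us bring in what is known about knots in solid tori.

\begin{lemma}\label{lem:solid}
Let $J$ be a knot with nonzero winding number in a solid torus $M$. If some surgery on $J$ is reducible and has compressible boundary, then the exterior of $J$ is a graph manifold.
\end{lemma}

\begin{proof}
The exterior of $J$ is irreducible with incompressible boundary. By Theorem~\ref{thm:sch}, the knot $J$ is a $(p,q)$-cable of some $J_1$, and $\partial M$ compresses after $\frac qp$-surgery on $J_1$. It suffices to show that the exterior $E$ of $J_1$ is a graph manifold.

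The torus $\partial M$ is incompressible in $E$, but it compresses in two fillings of the other boundary torus which are at distance $p\geq2$. Wu proved that in this situation there is an incompressible annulus in $E$ joining the two tori \cite[Theorem~1]{wu}. A neighborhood of the union of this annulus with $\partial E$ is the product of a pair of pants and a circle. Its complement $E'$ is irreducible with torus boundary. If $\partial E'$ were incompressible in $E'$, then $\partial M$ would remain incompressible in every filling except the one along the slope of the annulus. Thus $E'$ is a solid torus, and $E$ is a graph manifold.
\end{proof}

\begin{proposition}\label{prop:collar}
If $K$ has genus one and $N$ is a cable space, then $J$ can be isotoped into a collar of $T_+$ or $T_-$ in $N$.
\end{proposition}

\begin{proof}
The fibers on $T_+$ and $T_-$ are homologous in $N$ up to sign, so by \eqref{eq:match} they come from different slopes on $T$. Hence $T$ is the only JSJ torus of $Y$. Every non-separating torus in $Y$ is incompressible, so it can be isotoped into $N$ and is then parallel to $T$. We may therefore apply Proposition~\ref{prop:general}.

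Since $[c_+]\neq0$ in $H_1(N;\Q)$, we are in case (a), and $\ell$ is spanned by each of $[c_+]$ and $[c_-]$. If $\ell$ contained the class of a fiber, then $c_+$ and $c_-$ would both be fiber slopes, which we have just ruled out. It follows that
\begin{equation}\label{eq:notfiber}
[J] \text{ is not a rational multiple of the class of a fiber},
\end{equation}
and that $c_-$ is not the fiber slope.

Let $s_1,s_2,\dots$ be distinct slopes on $T_-$ at distance one from the fiber. Their distances from $c_-$ go to infinity. So for large $j$, the knot $J$ has nonzero winding number in the solid torus $N(s_j)$, and $H_1(X(s_j))\neq0$. Surgery on $J\subset N(s_j)$ gives $V\#X(s_j)$, which is reducible and has compressible boundary. By Lemma~\ref{lem:solid}, then, $N^\circ(s_j)$ is a graph manifold for all large $j$.

The manifold $N^\circ$ is irreducible with incompressible boundary. Let $R$ be its JSJ piece containing $T_-$, and note that $R$ has at least one other boundary torus. If $R$ were hyperbolic, then by Thurston's hyperbolic Dehn filling theorem $R(s_j)$ would be a hyperbolic JSJ piece of $N^\circ(s_j)$ for large $j$. Thus $R$ is Seifert fibered. It contains a vertical annulus $A$ which runs from an essential curve $h\subset T_-$ to another component $T'$ of $\partial R$. There are three cases.

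\smallskip
\noindent\emph{Case 1: $T'=T_+$.} Then $A$ is essential in $N$, hence vertical up to isotopy. Its complement is a fibered solid torus containing $J$, which contradicts \eqref{eq:notfiber}.

\smallskip
\noindent\emph{Case 2: $T'$ lies in the interior of $N$ and is incompressible in $N$.} Then $T'$ cuts off a collar of $T_+$ or $T_-$. This collar contains $J$, because $T'$ is not boundary-parallel in $N^\circ$.

\smallskip
\noindent\emph{Case 3: $T'$ is compressible in $N$.} The curve $A\cap T'$ is homotopically nontrivial in $N$, so $T'$ does not lie in a ball. It therefore bounds a solid torus $U\subset N$. This contains $J$, since $T'$ is incompressible in $N^\circ$. Let $w\geq1$ be the winding number of $A\cap T'$ in $U$.

If $w\geq2$, then the frontier of a neighborhood of $U\cup A$ is an essential annulus in $N$ with boundary slope $h$. Then $h$ is a fiber and $[J]$ is a rational multiple of $[h]$, contradicting \eqref{eq:notfiber}. So $w=1$, and a neighborhood of $U\cup A\cup T_-$ is a collar of $T_-$ containing $J$.
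\end{proof}

\begin{theorem}\label{thm:odd}
Let $K$ be a genus-one knot for which $N$ is a cable space, such as $P(-3,3,n)$ with $n$ odd. Then every partner of $K$ can be slid over $K$ to become an unknotted curve on $F$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:collar}, we can assume that $J$ lies in a collar $B\cong T\times I$. The manifold $N_J$ is the union of $B_J$ and a copy of $N$. Since $N_J$ has compressible boundary, some component of $\partial B_J$ must compress in $B_J$.

Scharlemann and Thompson \cite{st} proved the following. If $\Sigma\times\{0\}$ compresses after a nontrivial surgery on a knot in $\Sigma\times I$, where $\Sigma$ is a compact orientable surface, then the knot is parallel to an essential simple closed curve in $\Sigma\times\{0\}$, and the annulus between them determines the surgery slope.

So $J$ is isotopic in $Y$ to an essential curve $J'\subset T$ with its surface framing, and we may take $J'$ to lie in $F$. By Lemma~\ref{lem:basic}(1), we can slide $J$ to $J'$. If we cut $F$ along $J'$ and attach two meridian disks of the surgery solid torus, we get a disk in $S^3_0(J')$ bounded by $K$. Lemma~\ref{lem:basic}(2) now says that $J'$ is unknotted.
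\end{proof}

\section{The Whitehead double case}\label{sec:wh}

In this section $K=\Wh(C)$ for a nontrivial knot $C$. We let $Z\subset S^3\setminus K$ be the exterior of $C$, and $F$ the standard genus-one Seifert surface, which is disjoint from $Z$. The following is the untwisted analogue of \cite[Lemma~4.2]{bs}.

\begin{lemma}[{\cite[\S2]{ms}}]\label{lem:ms}
Every non-separating torus in $Y$ is isotopic to $T$. Moreover,
\[ N=(P\times S^1)\cup Z, \]
where $P$ is a pair of pants and the fiber $\{\mathrm{pt}\}\times S^1$ is glued to the longitude of $C$. The torus $\partial Z$ is a JSJ torus.
\end{lemma}

Thus Proposition~\ref{prop:general} applies, and we keep its notation. The fiber is nullhomologous in $N$. Writing $d^\pm\subset T_\pm$ for the corresponding components of $\partial P\times\{\mathrm{pt}\}$, we see that $H_1(N)$ is freely generated by $[d^+]$ and $[d^-]$, and that the image of $H_1(T_\pm)$ is spanned by $[d^\pm]$. By \eqref{eq:match}, the fibers on $T_+$ and $T_-$ come from different slopes on $T$.

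\begin{lemma}\label{lem:nota}
Case (a) of Proposition~\ref{prop:general} does not occur.
\end{lemma}

\begin{proof}
Suppose it does. The classes $[c_+]$ and $[c_-]$ both lie in $\ell$, which has dimension at most one, so one of them is zero. This means that $c_\epsilon$ is the fiber slope for some sign $\epsilon$. Then $c_{-\epsilon}$ is not the fiber slope, so $[J]$ is a nonzero multiple of $[d^{-\epsilon}]$. Filling along the fiber gives
\[ M:=N(c_\epsilon)\cong(S^1\times D^2)\#S^3_0(C), \]
where the meridian of $S^1\times D^2$ is the fiber on $T_{-\epsilon}$. On the other hand,
\[ M_J\cong\begin{cases}(S^1\times S^2)\#X&\text{if }\epsilon=+,\\ V\#(S^1\times S^2)&\text{if }\epsilon=-.\end{cases} \]
Either way $M_J$ is reducible, and its only closed prime summand is $S^1\times S^2$.

Any compressing disk for $\partial M$ meets $d^{-\epsilon}$ algebraically once, and so it must meet $J$. Thus $\partial M$ is incompressible in $M^\circ$.

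We claim that $M^\circ$ is also irreducible. Since $S^3_0(C)$ is irreducible, any sphere in $M^\circ$ separates $M$, and the side that does not contain $\partial M$ is either a ball or a punctured $S^3_0(C)$. This side cannot contain $J$, because $\partial M$ compresses on the other side. So if the sphere is essential in $M^\circ$, then $S^3_0(C)$ is a summand of $M_J$, which is impossible. This proves the claim, and it follows that all of $\partial M^\circ$ is incompressible.

Theorem~\ref{thm:sch} now says that $J$ is a cable knot and that $M_J$ has a lens space summand of order at least $2$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:inZ}
The knot $J$ can be isotoped into $Z$, and then the longitude of $C$ bounds a disk in $Z_J$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:nota} we have $\ell=0$. In particular $[c_+]=0$, so $c_+$ is the fiber slope. Let $A\subset P\times S^1$ be a vertical annulus from $T_+$ to $T_-$. Since $J$ is rationally nullhomologous in $N$, the class $[A]$ is represented by a surface in $N^\circ$ which is disjoint from the boundary of a neighborhood of $J$. We choose such a surface $S$ to be norm-minimizing, and to meet each of $T_\pm$ in a single fiber. Let $S_1$ be the component of $S$ that meets $T_+$. It is not a disk, because $T_+$ is incompressible in $N$.

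Suppose that $\chi(S_1)<0$. Then $S$ is not norm-minimizing in $N$, where it is homologous to $A$. It is not norm-minimizing in $N_J$ either, because there the essential curve $c_+\subset S_1$ is nullhomotopic and so $S_1$ compresses. As $N^\circ$ is irreducible, this contradicts Theorem~\ref{thm:gabai}.

Thus $S_1$ is an annulus from $T_+$ to $T_-$ which misses $J$. It is essential in $N$, so it is isotopic to a vertical annulus in the JSJ piece $P\times S^1$, and hence to $A$. Cutting $N$ along $A$ leaves $Z$ together with a collar, so we can isotope $J$ into $Z$.

Now $N_J=(P\times S^1)\cup Z_J$ has compressible boundary, so $\partial Z$ must compress in $Z_J$. If the compressing slope were not the fiber, then $N_J$ would be the connected sum of a closed manifold with either a cable space or $T^2\times I$, and its boundary would be incompressible. So the compressing slope is the fiber, which is the longitude of $C$.
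\end{proof}

\begin{theorem}\label{thm:wh}
Every partner of $\Wh(C)$ can be slid over $\Wh(C)$ to become an unknot $J\subset Z$ such that $C$ bounds a disk in $S^3_0(J)$.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:inZ} and \ref{lem:basic}(1), we can slide the partner to a knot $J\subset Z$ for which the longitude of $C$ bounds a disk $D\subset Z_J$. We have
\[ S^3_0(J)=Z_J\cup\nu(C), \]
where $\nu(C)$ is the solid torus containing $K$. A neighborhood of $\nu(C)\cup D$ is a ball in which $C$ is unknotted, with its longitude bounding $D$. Inside this ball $K$ is the untwisted double of an unknot, so it bounds a disk. Then $J$ is unknotted by Lemma~\ref{lem:basic}(2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:slice}]
We may assume that $C$ is nontrivial, and take $J$ as in Theorem~\ref{thm:wh}. Attach a $0$-framed $2$-handle to $S^3\times[0,1]$ along $J\times\{1\}$. Since $J$ is unknotted, we can then attach a $3$-handle and a $4$-handle to get the standard $4$-ball. The union of $C\times[0,1]$ with the disk in $S^3_0(J)$ is a slice disk for $C$.
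\end{proof}

\begin{remark}\label{rem:wh}
If $C$ has fusion number one, then by Lemma~\ref{lem:basic}(3) it bounds a disk in $S^3_0(U)$ for some unknotted partner $U$. Then $\Wh(C)$ bounds a disk there as well, so $U$ is also a partner of $\Wh(C)$. For example, the Whitehead double of the square knot has Property 2R non-vacuously.
\end{remark}

\section{The even pretzel case}\label{sec:even}

We finally turn to $P(-3,3,n)$ with $n$ even. The $0$-surgery is again toroidal, and we will show that this forces the partner to be unique. All we need to know about these knots is the following.

\begin{lemma}\label{lem:even}
Let $K=P(-3,3,n)$ with $n$ even and nonzero. Then $K$ has fusion number one, and it is fibered of genus two with Alexander polynomial $(t^2-t+1)^2$. The monodromy of the closed fiber of $Y$ is reducible and has infinite order.
\end{lemma}

\begin{proof}
The third twist region of $K$ is a band attached to the unlink $P(-3,3)$, and $K$ is obtained from the square knot by adding $n/2$ full twists to this band. Such twisting does not change knot Floer homology \cite[Theorem~1]{hw}, which determines the Alexander polynomial and detects fiberedness \cite{ni}. This proves the first sentence.

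The standard pretzel surface of $K$ is a punctured Klein bottle with boundary slope $2(-3+3)=0$, so $Y$ contains a Klein bottle. A neighborhood of it is a twisted $I$-bundle, and $Y$ is not a Dehn filling of this bundle because $\pi_1(Y)$ contains a genus-two surface group. Since $Y$ is irreducible, the boundary of the neighborhood is incompressible. Thus $Y$ is toroidal, and the monodromy is not pseudo-Anosov.

Ichihara and Jong \cite{ij} proved that no Montesinos knot except a trefoil has a toroidal, Seifert fibered surgery. So $Y$ is not Seifert fibered, and the monodromy is not periodic.
\end{proof}

From now on $K$ is any fibered knot with Alexander polynomial $(t^2-t+1)^2$, and $\varphi\colon\Sigma\to\Sigma$ is the monodromy of its closed fiber. By \cite[\S4]{gst}, any partner of a fibered knot is isotopic in $Y$ to a curve $J\subset\Sigma$ whose surgery framing is the surface framing. This curve is essential in $\Sigma$, since $J$ does not lie in a ball.

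The next lemma is close to the analysis of genus-two fibered knots in \cite{gst}, and the existence of the handlebody is an instance of a theorem of Casson and Gordon \cite{cg}. We include a direct proof.

\begin{lemma}\label{lem:handlebody}
The curves $J$ and $\varphi(J)$ are disjoint up to isotopy, and $\varphi$ extends over a handlebody $H$ in which $J$ bounds a disk.
\end{lemma}

\begin{proof}
Let $J'=\varphi^{-1}(J)$, and write $\Sigma_J$ for the result of compressing $\Sigma$ along $J$. Let $Q_0$ be the compression body built from $\Sigma\times[0,1]$ by attaching a $2$-handle along $J\times\{0\}$. Let $Q$ be obtained from $Q_0$ by attaching another $2$-handle along $J'\times\{1\}$. Then $W$ is formed from $Q$ by gluing $\Sigma_{J'}$ to $\Sigma_J$ via $\varphi$. These surfaces consist of tori and $\pi_1(W)$ is free, so $\partial Q$ is compressible in $Q$.

Jaco's handle addition theorem \cite{jaco} says that $\partial Q$ would be incompressible if $\partial Q_0\setminus J'$ were incompressible in $Q_0$. So $J'$ misses the boundary of some essential disk in $Q_0$. Up to isotopy, this boundary is either $J$ itself or the boundary of a punctured torus in $\Sigma$ in which $J$ is non-separating. Thus if $J'$ met $J$ essentially, then both curves would lie in such a punctured torus. In that case $Q$ would be the connected sum of $T^2\times I$ with $S^3$ or a lens space, and would have incompressible boundary. We conclude that $J$ and $J'$ can be made disjoint, and hence so can $J$ and $\varphi(J)$.

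If $J$ were separating, then $J'$ would be isotopic to $J$, as $\Sigma$ has genus two. Then $Q\cong(T^2\times I)\#(T^2\times I)$ would again have incompressible boundary. So $J$ is non-separating. It is not isotopic to $J'$, because $\pm1$ are not eigenvalues of $\varphi_*$. Therefore $J\cup J'$ is a cut system for a handlebody $H$.

Now $Q$ is the connected sum of a solid torus with boundary $\Sigma_J$ and meridian $J'$, and a solid torus with boundary $\Sigma_{J'}$ and meridian $J$. Hence $W$ is the connected sum of $S^1\times S^2$ with the manifold given by the genus-one Heegaard diagram $(\Sigma_J,J',\varphi(J))$. This manifold must be $S^1\times S^2$, so $\varphi(J)$ is isotopic to $J'$ in $\Sigma_J$, and thus it bounds a disk in $H$. Then $\varphi$ takes the cut system $J'\cup J$ of $H$ to another cut system $J\cup\varphi(J)$ of $H$, so it extends over $H$.
\end{proof}

\begin{proposition}\label{prop:unique}
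If $\varphi$ is reducible and has infinite order, then any two partners of $K$ are isotopic in $Y$.
\end{proposition}

\begin{proof}
Fix a nonempty $\varphi$-invariant multicurve $\Gamma\subset\Sigma$ whose components form a single orbit. Given a partner $J$, with handlebody $H$ as in Lemma~\ref{lem:handlebody}, we will show that $J$ is isotopic in $\Sigma$ to a component of $\Gamma$. This suffices, since those components are all isotopic in $Y$.

We use a theorem of McCullough \cite[Theorem~2]{mccullough}: if a product of Dehn twists about disjoint curves in $\partial H$ extends over $H$, then it agrees on $\partial H$ with a product of twists about disjoint disks and annuli bounded by copies of these curves. A twist about an annulus contributes opposite twists at its two ends. So if the exponents have nonzero sum, then at least one of the curves bounds a disk.

Suppose first that $\Gamma$ consists of separating curves, so that it is a single curve $\sigma$. The map $\varphi$ preserves each side of $\sigma$, since $\varphi_*$ has nonzero trace, and it acts on the homology of each side with characteristic polynomial $t^2-t+1$. Hence $\varphi^6$ is a power of the Dehn twist about $\sigma$, and this power is nonzero. Then $\sigma$ bounds a disk, which cuts $H$ into two solid tori. Their meridians are eigenvectors of $\varphi_*$, which is impossible because it has no real eigenvalues.

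So $\Gamma$ consists of non-separating curves. Their classes span an invariant isotropic subspace of $H_1(\Sigma;\Q)$, on which $\varphi_*$ must have characteristic polynomial $t^2-t+1$. If $m_1\subset\Gamma$ is one of the curves, then the classes of $m_1$, $m_2=\varphi(m_1)$, and $m_3=\varphi^2(m_1)$ are pairwise independent. Thus $\Gamma=m_1\cup m_2\cup m_3$, and $\Gamma$ cuts $\Sigma$ into two pairs of pants, each bounded by all three curves.

The map $\varphi^6$ preserves both pairs of pants and each $m_i$, so it is a product of twists about the $m_i$. The three exponents are equal because $\varphi^6$ commutes with $\varphi$, and they are nonzero because $\varphi$ has infinite order. So one of the $m_i$ bounds a disk in $H$, and by applying $\varphi$ we see that all three do.

Put the disjoint curves $J$ and $\varphi(J)$ in minimal position with respect to $\Gamma$, and suppose that $J$ meets $\Gamma$. An outermost arc of intersection between the disks they bound in $H$ gives a \emph{wave}, meaning a subarc of $J$ which is essential in one of the pairs of pants and has both endpoints on the same $m_i$. In either pair of pants, a curve has a wave at $m_i$ exactly when it meets $m_i$ more often than the other two curves combined. So $J$ has a wave at $m_i$ in both pairs of pants, and $\varphi(J)$ has a wave at $\varphi(m_i)\neq m_i$ in both. But waves at different boundary components of a pair of pants must intersect, which is a contradiction. Therefore $J$ misses $\Gamma$, and so it is isotopic to some $m_i$.
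\end{proof}

\begin{theorem}\label{thm:even}
Let $K=P(-3,3,n)$ with $n$ even and nonzero. Then $K$ has exactly one partner up to sliding over $K$, and it can be taken to be unknotted.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:even} and \ref{lem:basic}(3), the knot $K$ has an unknotted partner $U$. Lemma~\ref{lem:even} also lets us apply Proposition~\ref{prop:unique}, so every partner is isotopic to $U$ in $Y$. It can then be slid to $U$ by Lemma~\ref{lem:basic}(1).
\end{proof}

\begin{remark}
For $n=0$ the closed monodromy has order six. There is then no twisting about $\Gamma$ to force its components to bound disks, and this is the only step at which the argument fails for the square knot.
\end{remark}

\begin{thebibliography}{GST10}

\bibitem[BS22]{bs} J.~A. Baldwin and S.~Sivek. Zero-surgery characterizes infinitely many knots. arXiv preprint, 2022.

\bibitem[CC93]{cc} J.~Cantwell and L.~Conlon. Foliations of $E(5_2)$ and related knot complements. \emph{Proc. Amer. Math. Soc.}, 118:953--962, 1993.

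\bibitem[CG83]{cg} A.~J. Casson and C.~McA. Gordon. A loop theorem for duality spaces and fibred ribbon knots. \emph{Invent. Math.}, 74:119--137, 1983.

\bibitem[Gab87a]{gabai2} D.~Gabai. Foliations and the topology of $3$-manifolds. II. \emph{J. Differential Geom.}, 26:461--478, 1987.

\bibitem[Gab87b]{gabai3} D.~Gabai. Foliations and the topology of $3$-manifolds. III. \emph{J. Differential Geom.}, 26:479--536, 1987.

\bibitem[GST10]{gst} R.~E. Gompf, M.~Scharlemann, and A.~Thompson. Fibered knots and potential counterexamples to the Property 2R and Slice-Ribbon Conjectures. \emph{Geom. Topol.}, 14:2305--2347, 2010.

\bibitem[Gor83]{gordon} C.~McA. Gordon. Dehn surgery and satellite knots. \emph{Trans. Amer. Math. Soc.}, 275:687--708, 1983.

\bibitem[HW18]{hw} M.~Hedden and L.~Watson. On the geography and botany of knot Floer homology. \emph{Selecta Math.}, 24:997--1037, 2018.

\bibitem[IJ10]{ij} K.~Ichihara and I.~D. Jong. Toroidal Seifert fibered surgeries on Montesinos knots. \emph{Comm. Anal. Geom.}, 18:579--600, 2010.

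\bibitem[Jac84]{jaco} W.~Jaco. Adding a $2$-handle to a $3$-manifold: an application to Property R. \emph{Proc. Amer. Math. Soc.}, 92:288--292, 1984.

\bibitem[Kir97]{kirby} R.~Kirby, editor. Problems in low-dimensional topology. In \emph{Geometric topology (Athens, GA, 1993)}. Amer. Math. Soc., 1997.

\bibitem[LP72]{lp} F.~Laudenbach and V.~Po\'enaru. A note on $4$-dimensional handlebodies. \emph{Bull. Soc. Math. France}, 100:337--344, 1972.

\bibitem[McC06]{mccullough} D.~McCullough. Homeomorphisms which are Dehn twists on the boundary. \emph{Algebr. Geom. Topol.}, 6:1331--1340, 2006.

\bibitem[MS26]{ms} A.~Merz and D.~Santoro. Zero-surgery characterises Whitehead doubles. arXiv:2610.10338, 2026.

\bibitem[MZ22]{mz} J.~Meier and A.~Zupan. Generalized square knots and homotopy $4$-spheres. \emph{J. Differential Geom.}, 122:69--129, 2022.

\bibitem[Ni07]{ni} Y.~Ni. Knot Floer homology detects fibred knots. \emph{Invent. Math.}, 170:577--608, 2007.

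\bibitem[Sch90]{scharlemann} M.~Scharlemann. Producing reducible $3$-manifolds by surgery on a knot. \emph{Topology}, 29:481--500, 1990.

\bibitem[ST09]{st} M.~Scharlemann and A.~Thompson. Surgery on a knot in $(\text{surface}\times I)$. \emph{Algebr. Geom. Topol.}, 9:1825--1835, 2009.

\bibitem[Wu92]{wu} Y.-Q. Wu. Incompressibility of surfaces in surgered $3$-manifolds. \emph{Topology}, 31:271--279, 1992.

\end{thebibliography}

\end{document}
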